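\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}

\def\Z{\mathbf Z}
\def\Q{\mathbf Q}
\def\R{\mathbf R}
\def\C{\mathbf C}
\def\PP{\mathbf P^1}
\def\eps{\varepsilon}
\def\pu{\bullet}
\newcommand{\s}{\mathfrak S}
\newcommand{\Hur}{\mathcal H}
\newcommand{\Hnf}{\mathcal H^{\mathrm{nf}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\CHur}{\mathrm{CHur}}

\title{A Madsen--Weiss theorem for Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hurwitz space of non-factoring covers of $\PP$ of fixed degree $d$ and genus $g$ has the integral homology of a space of sections, in a range growing linearly with $g$. This determines its rational cohomology ring in that range. For every $d\geq4$ the stable cohomology is not tautological, and its odd part grows exponentially.
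\end{abstract}
\maketitle

\section{Introduction}

Fix an integer $d\geq3$. Let $\Hur_{d,g}$ be the Hurwitz stack of degree $d$ maps from a smooth connected complex curve of genus $g$ to $\PP$, taken up to automorphisms of the target and with no condition on the ramification. We write $\Hnf_{d,g}$ for the open substack of maps that do not factor through an intermediate curve. It is all of $\Hur_{d,g}$ when $d$ is prime.

For the moduli space of curves, Madsen and Weiss \cite{MW} identified the integral homology in a stable range with that of a space defined by homotopy theory. They deduced Mumford's conjecture that the stable rational cohomology ring is freely generated by tautological classes. Here we prove the corresponding comparison theorem for $\Hnf_{d,g}$, for every $d$, and obtain from it an explicit differential graded algebra that computes the rational cohomology ring for $g\gg0$. It turns out that this ring is generated by tautological classes only for $d=3$.

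For $d\leq5$ one can study $\Hur_{d,g}$ through structure theorems, which present it as the complement of a discriminant. In this way Patel and Vakil \cite{PV} for $d=3$, and Canning and Larson \cite{CL1,CL2} for $d\leq5$, showed that the rational Chow ring of $\Hnf_{d,g}$ is tautological in low codimension and computed it there. Zheng \cite{Zh} proved that for $d=3$ the stable rational cohomology ring equals the tautological ring. No such presentation is known for $d\geq6$, so the general h-principle for complements of discriminants \cite{Au} does not apply.

A second line of work, begun by Ellenberg, Venkatesh and Westerland \cite{EVW}, concerns covers with prescribed local monodromies, whose branch points never collide. Landesman and Levy proved homological stability for these spaces and computed their stable rational homology \cite{LL1,LL2}. The result closest to ours is due to Bianchi \cite{Bi2}. For every $d$, he expresses the stable rational cohomology of $\Hur_{d,g}$, factoring covers included, through twisted cohomology groups of Hurwitz spaces of smaller degree. Thus the stabilization of the rational Betti numbers is not new. His isomorphisms are isomorphisms of $\Q$-vector spaces and are not multiplicative \cite[Remark~1.8]{Bi2}. What we add is the integral theorem, the cup product, and the existence and growth of non-tautological classes.

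Our proof combines the stability theorem of \cite{LL1} with the scanning method of Segal and McDuff \cite{Se,McD,MS}. Group completions of monoids of covers of a rectangle have been studied before, in \cite{RW} for distinct branch points and by Bianchi \cite{Bi1} for colliding ones. The second half of Section~\ref{proof} is a variant of Bianchi's delooping theorem. We give a direct proof, because we need the double delooping to be a particular algebraic stack, that of first-order jets of covers, and the equivalence to be a particular map.

\subsection*{Notation}
Homology has integer coefficients unless others are indicated. For a map $Y\to E$ we write $H_\pu(E,Y)$ for the homology of the mapping cylinder relative to $Y$. For a partition $\lambda$ of $d$ we set $|\lambda|=\sum_i(\lambda_i-1)$, and as an index we abbreviate the partition $(1,\dots,1)$ to $0$. Branch points are counted with multiplicity: a point with ramification profile $\lambda$ counts $|\lambda|$ times. A cover in $\Hur_{d,g}$ then has $b=2g+2d-2$ branch points.

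\section{The result}

Let $X_g$ be the space of non-factoring covers of a fixed $\PP$ of degree $d$ and genus $g$. It is a smooth connected Deligne--Mumford stack of dimension $b$, and $\Hnf_{d,g}=[X_g/\PGL_2]$.

The \emph{standard cover of type $\lambda$} is the disjoint union of the maps $y_i\mapsto y_i^{\lambda_i}$. Its restriction to $R=\C[\eps]/(\eps^2)$ is given by the algebra
$$B_\lambda=\prod_iR[y_i]/(y_i^{\lambda_i}-\eps).$$
Let $J$ be the variety of $R$-algebra structures on the module $R^d$ that are isomorphic to some $B_\lambda$. The group $G=\GL_d(R)$ acts on $J$, with one orbit $J_\lambda$ for each $\lambda$. So does $G^+=G\rtimes\C^*$, where $\C^*$ rescales $\eps$. We consider the homotopy quotients
$$F=(J\times EG^+)/G,\qquad F^+=F/\C^*,$$
and denote the strata of $F$ by $F_\lambda$. The open stratum $F_0$ is a classifying space for the symmetric group $\s_d$.

The tangent bundle of a Riemann surface $S$ has an associated bundle $F_S\to S$ with fibre $F$. A cover $f:C\to S$ determines a section of $F_S$, which classifies the algebras $f_*\mathcal O_C\otimes\mathcal O_S/\mathfrak m_p^2$ for $p\in S$. This works in families, and the only choice involved, that of a classifying map, lies in a contractible space. We call the resulting maps \emph{jet maps}.

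For $B\in J$, the discriminant of $B/\eps B$ is an element of the line $\det(B/\eps B)^{-2}$ which is non-zero exactly on $J_0$. Let $\xi\in H^2(F^+)$ be the first Chern class of this line bundle. The discriminant lifts $\xi$ to a class relative to the open stratum. The \emph{degree} of a section, which must take values in $F_0$ along the boundary if there is one, is the integral of $\xi$. For a cover it is the number of branch points. Let $\Gamma_b$ be the space of continuous sections of $F_{\PP}$ of degree $b$.

\begin{thm}
For every $d\geq3$ there is a constant $N$ such that the jet map $X_g\to\Gamma_b$ induces an isomorphism on $H_k(-;\Z)$ for $g\geq N(k+1)$. The same holds for the induced map from $\Hnf_{d,g}$ to the homotopy quotient of $\Gamma_b$ by $\PGL_2(\C)$.
\end{thm}

To make this explicit with rational coefficients, consider the subalgebra
$$A=\Q[t,q_1,q_2,\dots]\subset\prod_{\lambda\vdash d}\Q[t],\qquad q_k=\Big(t^k\sum_i\lambda_i^{1-k}\Big)_\lambda .$$
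It is graded by \emph{weight}, where $t$ has weight $1$. We will see that $A$ is the rational cohomology of $F^+$ and that $\xi=q_1-dt$. Choose a minimal resolution $\Q[t]\otimes\Lambda V\to A$ by a free graded-commutative differential algebra. Here $V=\bigoplus V_{j,w}$, where $w$ is the weight and $j$ the homological degree. The differential preserves $w$ and lowers $j$ by one. By minimality, $V_{j,w}=0$ for $j\geq w$, and we may take $V_{0,1}=\Q\xi$.

\begin{dfn}
Let $V'$ and $V''$ be two copies of $V$, with the weights in $V''$ lowered by one. Let $z$ and $c$ be cycles of weights $1$ and $2$ and homological degree $0$. We set
$$M_b=\big(\Q[c]\otimes\Lambda(V'\oplus V'')\big)/(\xi''-b).$$
Its differential is the unique one for which the algebra map
$$\Q[t]\otimes\Lambda V\longrightarrow M_b[z]/(z^2-c),\qquad t\mapsto-2z,\quad v\mapsto v'+zv''$$
is a chain map. An element of bidegree $(j,w)$ has cohomological degree $2w-j$.
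\end{dfn}

\begin{cor}
Let $d\geq3$.
\begin{enumerate}
\item For $g\geq N(k+1)$, the rings $H^\pu(\Hnf_{d,g};\Q)$ and $H^\pu(M_b)$, truncated above degree $k$, are isomorphic. In particular, $\beta_k=\dim H^k(\Hnf_{d,g};\Q)$ is independent of $g$ for $g\gg0$.
\item If $d\geq4$, then
$$\limsup_{k\ \mathrm{odd}}\beta_k^{1/k}>1\qquad\text{and}\qquad\limsup_{k\ \mathrm{even}}\beta_k^{1/k}>1.$$
\item If $d=4$, then $\beta_9\neq0$.
\end{enumerate}
\end{cor}

The tautological ring of \cite{CL1,CL2} is generated by $c$ and the classes $q_k',q_k''$. It lies in even degrees, and it grows polynomially because $A$ is finitely generated. So for $d\geq4$ there are non-tautological stable classes of both parities.

Some limits of these statements should be kept in mind. The space $\Gamma_b$ and the algebra $M_b$ depend on $g$, and we do not claim that the integral homology groups or the cup product are independent of it. We do not treat factoring covers or bases of positive genus. Finally, we have not tried to optimize $N$, which comes from the following result.

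Let $c_1,\dots,c_u$ be the non-trivial conjugacy classes of $\s_d$, with $c_1$ the class of transpositions. Let $\CHur_{n_1,\dots,n_u}$ be the space of covers of a rectangle that have monodromy group $\s_d$, sheets numbered along the lower edge, and $n_i$ distinct branch points with local monodromy in $c_i$.

\begin{prop}[{\cite[Theorem~1.4.1]{LL1}}]\label{LL}
There is a constant $N_0\geq1$, depending only on $d$, with the following property. For every transposition $\tau$, adding a branch point with monodromy $\tau$ induces an isomorphism
$$H_k(\CHur_{n_1,n_2,\dots,n_u})\longrightarrow H_k(\CHur_{n_1+1,n_2,\dots,n_u})$$
whenever $n_1\geq N_0(k+1)$.
\end{prop}

Here the theorem of \cite{LL1} is applied to the union of those classes $c_i$ that occur.

We now let the branch points collide. For $\sigma\in\s_d$, let $C_n(\sigma)$ be the space of covers of a rectangle that have monodromy group $\s_d$, sheets numbered along the lower edge, $n$ branch points, and monodromy $\sigma$ along the boundary. We always assume that $n$ has the parity of $\sigma$. Fix a loop in $F_0$ representing $\sigma$, and let $\Omega^2_n(\sigma)$ be the space of its extensions to maps of degree $n$ from the rectangle to $F$. The main step towards the theorem is its version for the rectangle.

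\begin{lem}\label{main}
The jet map $C_n(\sigma)\to\Omega^2_n(\sigma)$ induces an isomorphism on $H_k$ for $n\geq N_0(k+2)$.
\end{lem}

In Section~\ref{covers} we stratify spaces of covers by the ramification over one point, and use this to deduce the theorem from Lemma~\ref{main}. The same stratification enters the proof of the lemma in Section~\ref{proof}. The corollary is proved in Section~\ref{rational}.

\section{Covers and their jets}\label{covers}

Let $S$ be $\PP$ or a closed connected region of $\C$ with piecewise linear boundary. A \emph{cover} of $S$ is a proper holomorphic map of degree $d$ onto $S$, with smooth and possibly disconnected source, which is unbranched along $\partial S$. By the Riemann existence theorem, it amounts to a closed discrete set $D$ in the interior of $S$ and a $d$-sheeted covering space of $S\setminus D$ with non-trivial monodromy around each point of $D$. In particular, covers can be pulled back along orientation-preserving topological embeddings.

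If $S\neq\PP$, we always number the sheets along a specified part of $\partial S$. If $S=\PP$, we only consider covers with monodromy group $\s_d$. In both cases there are no automorphisms.

\begin{dfn}
Let $f$ be a cover with branch locus $D$. Choose a compact subsurface $K\subset S$ whose boundary avoids $D$, and disjoint small open discs around the points of $D\cap K$. The corresponding \emph{basic neighbourhood} of $f$ consists of the covers that are isomorphic to $f$ over the complement of the discs in $K$, compatibly with the numberings, and have as many branch points as $f$ in each disc.
\end{dfn}

Thus branch points may collide, and they may disappear at infinity if $S$ is not compact. The resulting spaces are regular and second countable, hence metrizable. Pulling back along an isotopy of embeddings is continuous.

Their local structure is classical. Let $T_\lambda$ be the space of covers of the unit disc with $|\lambda|$ branch points, identified along the boundary with the standard cover of type $\lambda$. By the Riemann--Hurwitz formula, the source of such a cover is a union of discs. Gluing in the standard cover outside the unit disc turns it into a unique tuple of polynomials
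\begin{equation}\label{poly}
P_i(y)=y^{\lambda_i}+a_{i,2}y^{\lambda_i-2}+\dots+a_{i,\lambda_i}
\end{equation}
with all critical values in the open unit disc.

The branch divisor is a weighted homogeneous function of the $a_{i,j}$, and it is concentrated at $0$ only when they all vanish. It is therefore a proper function of them, and the bijection just described is a homeomorphism. So $T_\lambda$ is an open neighbourhood of $0$ in $\C^{|\lambda|}$, star-shaped for an action of $\R_{>0}$ with positive weights. The automorphism group $Z_\lambda$ of the standard cover acts linearly on it.

It follows that the jets of a cover vary continuously. For compact $S$, the $a_{i,j}$ are local coordinates that make the space of covers a complex manifold, and for $S=\PP$ this is the usual structure.

\begin{lem}\label{jets}
The variety $J$ is smooth. The algebras $\prod_iR[y_i]/(P_i(y_i)-\eps)$, with $P_i$ as in \eqref{poly}, form a transversal slice to $J_\lambda$, which thus has codimension $|\lambda|$. The stratum $F_\lambda$ is a classifying space for $Z_\lambda$, and $F$ is simply connected.
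\end{lem}

\begin{proof}
A flat deformation of $R[y]/(y^e-\eps)$ is generated by a lift of $y$, so it is given by a deformation of the monic polynomial $y^e-\eps$. Hence deformations are unobstructed. A nearby polynomial has the form $P(y)-\eps U(y)$ with $U$ non-zero at the roots of $P$, so it defines a product of algebras of the same kind. Therefore $J$ is a smooth open subscheme of the scheme of all commutative $R$-algebra structures on $R^d$.

The normal space to an orbit is the space of first-order deformations up to isomorphism. For each factor this is $R[y]/(y^e-\eps,ey^{e-1})$, with basis $1,y,\dots,y^{e-2}$. This proves the claim about the slice.

An automorphism of $B_\lambda$ permutes factors of equal length and acts on the cotangent line of the $i$th factor by a $\lambda_i$th root of unity. This defines a surjection onto $Z_\lambda$ with unipotent kernel, so $F_\lambda\simeq BZ_\lambda$. Finally, $\pi_1(F_0)=\s_d$ surjects onto $\pi_1(F)$. The kernel contains a meridian of the stratum of codimension one, which is a transposition.
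\end{proof}

Let $P$ be the space of covers of the closed upper half-plane, numbered along the real axis. Let $X_g^\circ\subset X_g$ be the open subset of covers with monodromy group $\s_d$. In the next lemma, $Y$ is either $P$ or $X^\circ_g$. Accordingly, $p$ is the point $(0,2)$ or the point $\infty$, with its usual local coordinate.

Suppose that we have a Serre fibration $E\to F$ and a map $Y\to E$, such that the composition classifies the jet at $p$. We write $Y_\lambda$ and $E_\lambda$ for the preimages of $F_\lambda$, and $\tilde Y_\lambda$ and $\tilde E_\lambda$ for their pull-backs to the universal cover of $F_\lambda$. Then $\tilde E_\lambda$ is weakly equivalent to the fibre of $E\to F$. A point of $\tilde Y_\lambda$ is a cover together with an identification of its germ at $p$ with the standard cover of type $\lambda$.

\begin{lem}\label{compare}
Assume that $H_k(\tilde E_\lambda,\tilde Y_\lambda)=0$ for all $\lambda$ and all $k<m$. Then $H_k(E,Y)=0$ for $k<m$, and $H_m(E,Y)$ is the group of $\s_d$-coinvariants of $H_m(\tilde E_0,\tilde Y_0)$.
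\end{lem}

\begin{proof}
Filter $Y$ and $E$ by the open subsets $Y_{\leq r}$ and $E_{\leq r}$ on which $|\lambda|\leq r$. Fix $\lambda$ with $|\lambda|=r$. We first construct a tubular neighbourhood of $Y_\lambda$ in $Y_{\leq r}$.

For $f\in Y_{\leq r}$, let $\delta(f)$ be the minimum of $1/2$ and the distance from $p$ to the $(r+1)$st nearest branch point. This function is positive and continuous. Let $\Delta_f$ be the open disc of radius $\delta(f)/2$ around $p$. Suppose that $\Delta_f$ contains $r$ branch points and that the monodromy along $\partial\Delta_f$ has type $\lambda$. Replacing $f$ over $\Delta_f$ by the standard cover then gives a cover $\bar f$ with $\delta(\bar f)=\delta(f)$.

Let $U_\lambda$ be the open set of all such $f$ for which $\bar f$ lies in $Y$. Conversely, one may insert any element of $T_\lambda$, suitably rescaled, into any $\bar f\in Y_\lambda$, as this can only enlarge the monodromy group. Hence
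$$U_\lambda\cong\tilde Y_\lambda\times_{Z_\lambda}T_\lambda$$
is a bundle of open $2r$-cells with zero section $Y_\lambda$.

By Lemma~\ref{jets}, the Thom class of $F_\lambda$ pulls back to a generator of $H^{2r}(T_\lambda,T_\lambda\setminus0)$ on each fibre, so it pulls back to a Thom class of $U_\lambda$. Since $E\to F$ is a fibration, it also gives a Thom isomorphism on the preimage in $E$ of a tubular neighbourhood of $F_\lambda$. After shrinking its fibres, we may assume that $U_\lambda$ maps into this preimage. Cap product with the Thom class is then compatible with $Y\to E$. By excision and the five lemma we obtain long exact sequences
$$H_k(E_{\leq r-1},Y_{\leq r-1})\to H_k(E_{\leq r},Y_{\leq r})\to\bigoplus_{|\lambda|=r}H_{k-2r}(E_\lambda,Y_\lambda)\to\cdots$$

By the Cartan--Leray spectral sequence, $H_k(E_\lambda,Y_\lambda)$ vanishes for $k<m$ and equals the $Z_\lambda$-coinvariants of $H_m(\tilde E_\lambda,\tilde Y_\lambda)$ for $k=m$. So the strata with $r\geq1$ contribute only in degrees at least $m+2$, and both claims follow.
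\end{proof}

\begin{proof}[Proof of the Theorem, assuming Lemma~\ref{main}]
The monodromy group of a non-factoring cover is primitive, and a primitive group containing a transposition is $\s_d$. So a cover in $X_g\setminus X^\circ_g$ has no simple branch point, and has at most $b/2$ distinct ones. Thus $X_g\setminus X_g^\circ$ has real codimension at least $b$, and we may replace $X_g$ by $Y=X_g^\circ$.

Let $E=\Gamma_b$, mapping to $F$ by evaluation at $\infty$. Let $W$ be the closure of the complement in $\PP$ of a rectangle centred at $0$. By pushing the other branch points away from $\infty$, we see that $\tilde Y_\lambda$ is weakly equivalent to its subspace of covers that are standard over $W$. This subspace is $C_{b-|\lambda|}(\sigma)$, for a permutation $\sigma$ of type $\lambda$.

As $W$ is contractible, $\tilde E_\lambda$ is weakly equivalent to the space of sections that agree on $W$ with the jets of the standard cover. This space is $\Omega^2_{b-|\lambda|}(\sigma)$, and the map $\tilde Y_\lambda\to\tilde E_\lambda$ becomes the map of Lemma~\ref{main}.

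By Lemma~\ref{compare}, $H_k(\Gamma_b,X_g^\circ)$ therefore vanishes for $b-d+1\geq N_0(k+2)$. This proves the first statement. For the second, take the jets of the universal family over the homotopy quotient of $X_g$. This gives a map of fibrations over $B\PGL_2(\C)$ which is the jet map on fibres, and we compare the Serre spectral sequences.
\end{proof}

\section{Proof of Lemma~\ref{main}}\label{proof}

We begin by extending Proposition~\ref{LL} to colliding branch points. The stratification argument is the one used for symmetric products in \cite{KMT}.

\begin{lem}\label{stability}
Adding a branch point whose monodromy is a transposition $\tau$ induces an isomorphism $H_k(C_n(\sigma))\to H_k(C_{n+1}(\sigma\tau))$ for $n\geq N_0(k+2)$.
\end{lem}

\begin{proof}
We treat all $\sigma$ at once and write $C_n=\bigsqcup_\sigma C_n(\sigma)$. Place the old branch points in the left half of the rectangle, and let the new one vary in the interior $\Delta$ of the right half. The map then becomes an open embedding of manifolds $C_n\times\Delta\to C_{n+1}$.

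The target is stratified by the complex submanifolds $\CHur_{n_1+1,n_2,\dots,n_u}$, together with strata that have no simple branch point. The latter have real codimension at least $n+1$. Each of the former meets the image in $\CHur_{n_1,\dots,n_u}\times\Delta$. If its complex codimension is $e$, then $n_1\geq n-2e$, because a branch point of multiplicity $r\geq2$ contributes $r-1\geq r/2$ to $e$.

Now let $n\geq N_0(k+1)$. Filtering by codimension and using the Thom isomorphisms, we see that $H_k(C_{n+1},C_n\times\Delta)$ vanishes if all the groups
$$H_{k-2e}(\CHur_{n_1+1,n_2,\dots,n_u},\CHur_{n_1,\dots,n_u})$$
do. They vanish by Proposition~\ref{LL}, since $n_1\geq n-2e\geq N_0(k-2e+1)$.
\end{proof}

It remains to identify the limit for $n\to\infty$. Let $Q$ be the space of covers of the strip $\R\times[0,1]$, numbered along both boundary lines. The jets along $\{0\}\times[0,1]$ form a path in $F$. The numberings lift its end points to the universal cover of $F_0$, which is contractible. We take the space of paths with such lifts as our model of the loop space $\Omega F$, and obtain a map $\gamma:Q\to\Omega F$.

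\begin{lem}\label{strip}
The map $\gamma$ is a weak homotopy equivalence.
\end{lem}

\begin{proof}
Stacking two strips makes $Q$ an H-space. It is connected. Indeed, stretching the strip horizontally around an unbranched vertical segment joins any cover to an unbranched one. Unbranched covers are classified by the permutation $\sigma$ comparing the two numberings, and a cover with a single simple branch point joins $\sigma$ to $\sigma\tau$. By Lemma~\ref{jets}, $\Omega F$ is a connected H-space as well. It is therefore enough to show that $L_\pu=H_\pu(\Omega F,Q)$ vanishes.

We apply Lemma~\ref{compare} to $Y=P$. For $E$ we take the space of paths in $F$ with a lift of the initial point to the universal cover of $F_0$, fibred over $F$ by the end point. The map $Y\to E$ takes jets along the segment from $(0,0)$ to $p=(0,2)$. The space $E$ is contractible. So is $P$, because we can translate a cover upwards to infinity and fill in with the trivial cover. Hence $H_\pu(E,Y)=0$.

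We claim that $H_\pu(\tilde E_\lambda,\tilde Y_\lambda)\cong L_\pu$ for every $\lambda$. Put $W=[-1,1]\times[1,\infty)$, and let $Y'\subset\tilde Y_\lambda$ consist of the covers that are unbranched over $W\setminus\{p\}$. There is an isotopy of embeddings $e_s$, $s\geq0$, of the half-plane into itself with the following properties: it starts at the identity, it fixes $p$ and the real axis, it satisfies $e_s(W)\subset W$, and it eventually carries $W$ into any given neighbourhood of $p$. For instance, one can first compress vertically and then contract towards $p$. Pulling back along $e_s$ preserves $Y'$ and eventually moves any compact subset of $\tilde Y_\lambda$ into $Y'$. So $Y'\to\tilde Y_\lambda$ is a weak equivalence.

A cover in $Y'$ is identified with the standard one over $W$, and we fix a numbering of the standard cover along the line $\partial W$. The closure of the complement of $W$ is homeomorphic to the strip, by a homeomorphism that is the identity on $[-1,1]\times[0,1]$. This gives $Y'\cong Q$. Up to homotopy, the map $Y'\to\tilde E_\lambda$ is $\gamma$ followed by concatenation with a fixed path, namely the jets of the standard cover from $(0,1)$ to $p$. This concatenation is an equivalence $\Omega F\to\tilde E_\lambda$, which proves the claim.

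Suppose now that $L_m$ is the first non-zero group. By Lemma~\ref{compare}, the $\s_d$-coinvariants of $H_m(\tilde E_0,\tilde Y_0)\cong L_m$ vanish. The group $\s_d$ acts trivially on $H_\pu(\tilde E_0)$, because $F$ is simply connected. It acts on $\tilde Y_0\simeq Q$ by changing the upper numbering. Up to homotopy this is multiplication by a point of the connected H-space $Q$, so the action on $H_\pu(\tilde Y_0)$ is trivial too.

Thus $L_m$ is an extension of one trivial $\s_d$-module by another. Being non-zero, it has a non-zero quotient with trivial action. This is a contradiction.
\end{proof}

Let $\mathcal C$ be the space of all covers of a rectangle, numbered along the lower edge, with any monodromy group and any number of branch points. Let $\mathcal C(\sigma)$ be the part with boundary monodromy $\sigma$. Horizontal juxtaposition makes $H_\pu(\mathcal C)$ a ring. For a transposition $\tau$, we also write $\tau$ for a cover with a single branch point, of monodromy $\tau$. Put
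$$\mu=\prod_\tau\tau\cdot\tau\in\mathcal C(1).$$
This cover has monodromy group $\s_d$ and $\nu=d(d-1)$ branch points. Let $\mathcal C_\infty=\bigsqcup_\sigma\mathcal C_\infty(\sigma)$ be the mapping telescope of right multiplication by $\mu$.

A cover with trivial boundary monodromy defines a central element of $H_\pu(\mathcal C)$. Indeed, it can be shrunk and moved along the lower edge past any other cover without changing the numbering of the latter. Hence $H_\pu(\mathcal C_\infty)=H_\pu(\mathcal C)[\mu^{-1}]$, and in this ring every $\tau$ is invertible. Any cover can be deformed into a product of covers $\tau$. Therefore
\begin{equation}\label{invertible}
\text{left multiplication by any $f\in\mathcal C$ is an automorphism of $H_\pu(\mathcal C_\infty)$.}
\end{equation}

Translating a cover across the strip from right to left defines a map $\iota:\mathcal C(1)\to\Omega Q$.

\begin{lem}\label{completion}
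There is a homology isomorphism $\mathcal C_\infty(1)\to\Omega Q$ whose restriction to the $j$th stage of the telescope is homotopic to $\iota$ multiplied by the loop $\iota(\mu)^{-j}$.
\end{lem}

\begin{proof}
Let $K$ be the space of covers of $(-\infty,2]\times[0,1]$, numbered along the whole boundary. It is contractible by translation to the left. Identify $(-\infty,1)$ with $\R$ by a homeomorphism that is the identity on $(-\infty,1/2]$. Restriction then gives a map $r:K\to Q$.

Compressing $[1,2]$ into $[1,3/2]$ and inserting $\mu$ on the right defines a self-map of $K$ over $Q$. Its telescope $K_\infty$ is contractible, so the homotopy fibre of $r:K_\infty\to Q$ is $\Omega Q$.

For a finite non-empty set $I\subset\R$, let $Q_I\subset Q$ be the open set of covers that are unbranched over $I\times[0,1]$. The $Q_I$ are the finite intersections of an open cover of $Q$. So $Q$ and $K_\infty$ are the homotopy colimits of the $Q_I$ and of the $r^{-1}(Q_I)$, respectively \cite{DI}. Cutting along the segment at $\max I$ gives
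$$Q_I=\bigsqcup_\sigma Q_I^-(\sigma)\times Q^+,\qquad r^{-1}(Q_I)=\bigsqcup_\sigma Q^-_I(\sigma)\times\mathcal C_\infty(\sigma).$$
Here $\sigma$ compares the two numberings along the cut, and $Q^-_I(\sigma)$ and $Q^+$ parametrize the parts to the left and to the right of it. The space $Q^+$ is contractible by translation to the right. So the homotopy fibres of $r^{-1}(Q_I)\to Q_I$ are the spaces $\mathcal C_\infty(\sigma)$.

For $I\subset I'$ and $f\in Q_{I'}$, the map between the homotopy fibres over $f$ is left multiplication by the part of $f$ lying between $\max I$ and $\max I'$. It is a homology isomorphism by \eqref{invertible}. We now use the criterion of McDuff and Segal \cite[Proposition~4]{MS} in its homotopy invariant form: if all transition maps between the homotopy fibres of a map of diagrams are homology isomorphisms, then so are the maps from these fibres to the homotopy fibre of the map of homotopy colimits. Over the trivial cover this gives a homology isomorphism $\mathcal C_\infty(1)\to\Omega Q$.

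On the initial stage this map is given by the contraction of $K$, so it is $\iota$. The self-map of $K$ induces a self-map of the homotopy fibre $\Omega Q$ that commutes with the action of $\Omega Q$. It is therefore multiplication by the image of the base point, which is $\iota(\mu)$. This gives the formula for the later stages.
\end{proof}

We can now finish the proof of Lemma~\ref{main}. The composition $\Omega\gamma\circ\iota:\mathcal C(1)\to\Omega^2F$ records the jets of a cover along all vertical segments, so it is the jet map. Since $\mu$ has monodromy group $\s_d$, covers with a smaller monodromy group can be omitted from the telescope. Restricting to the components of degree $n$, Lemmas~\ref{strip} and~\ref{completion} give an isomorphism
$$\varinjlim_jH_\pu(C_{n+j\nu}(1))\longrightarrow H_\pu(\Omega^2_n(1))$$
which is induced by the jet map for $j=0$. By Lemma~\ref{stability}, this proves the case $\sigma=1$.

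For general $\sigma$, choose transpositions with $\sigma\tau_1\cdots\tau_l=1$. Attaching the fixed cover $\tau_1\cdots\tau_l$ on the right gives a map $C_n(\sigma)\to C_{n+l}(1)$, which is an isomorphism on $H_k$ by Lemma~\ref{stability}. Attaching its jets gives a homotopy equivalence $\Omega^2_n(\sigma)\to\Omega^2_{n+l}(1)$. These two maps commute with the jet maps up to homotopy, so the general case follows.\qed

\section{Proof of the Corollary}\label{rational}

We first compute the cohomology of $F^+$ by restriction to the orbits, as in \cite{AB,Ri}. Let $t\in H^2(F^+)$ be the Chern class of the cotangent line $\C\eps$, and put
$$h(s)=\sum_{\lambda\vdash d}s^{|\lambda|}.$$

\begin{lem}\label{cohF}
Restriction to the orbits identifies $H^\pu(F^+;\Q)$ with $A$, where weight $w$ corresponds to degree $2w$, and it identifies $\xi$ with $q_1-dt$. The algebra $A$ is free over $\Q[t]$, and $A/tA$ has Hilbert series $h(s)$.
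\end{lem}

\begin{proof}
Modulo a unipotent group, the stabilizer of $B_\lambda$ in $G^+$ is an extension of $\C^*$ by $Z_\lambda$. So the equivariant cohomology of $J_\lambda$ is $\Q[t]$. The maximal torus of the stabilizer acts on $y_i$ through the rational character $t/\lambda_i$. In particular, $\xi$ restricts to
$$-2\sum_i\sum_{j=0}^{\lambda_i-1}jt/\lambda_i=-|\lambda|t,$$
which is the $\lambda$-component of $q_1-dt$.

All these groups lie in even degrees, so the Gysin sequences of the filtration by codimension are short exact. Hence $H^\pu(F^+;\Q)$ is free over $\Q[t]$, with one generator of degree $2|\lambda|$ for each $\lambda$. By Lemma~\ref{jets}, the characters of the normal space to $J_\lambda$ are $jt/\lambda_i$ for $2\leq j\leq\lambda_i$, up to sign. So the Euler class of each orbit is not a zero divisor. By induction on the codimension, we get the following statement:
\begin{equation}\label{inject}
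\text{a class of degree $2k$ that vanishes on all $J_\lambda$ with $|\lambda|\leq k$ is zero.}
\end{equation}

Next, let $\pi$ be the finite flat Gorenstein family over $J$ with fibres $\operatorname{Spec}(B/\eps B)$, and put $\omega=c_1(\omega_\pi)+t$. For a family of covers, $\omega$ is the relative canonical class of the source. On the $i$th factor of $B_\lambda$ the sheaf $\omega_\pi$ is generated by $dy_i/d(y_i^{\lambda_i})$, so $\omega$ restricts to $t/\lambda_i$. The trace $\pi_*$ commutes with base change and counts points with their multiplicities. Hence $\pi_*(\omega^k)$ restricts to $q_k$, and $A\subset H^\pu(F^+;\Q)$.

To prove equality we count dimensions. Set $t=1$. Then $q_j-d=\sum_i(\lambda_i^{1-j}-\lambda_i)$ depends only on the parts of $\lambda$ larger than $1$. So it is a function on the set $\Pi$ of all finite multisets of integers $\geq2$, independently of $d$. Suppose that a polynomial of weight at most $k$ in these functions vanishes on $\Pi_k=\{\lambda\in\Pi:|\lambda|\leq k\}$. Applying \eqref{inject} for every $d$, we see that it vanishes on $\Pi$.

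The functions $q_j-d$ are additive under union of multisets, and the functions $e\mapsto e^{1-j}-e$ are linearly independent. So the image of $\Pi$ under the first $k$ of them is a semigroup spanning $\Q^k$. It is Zariski dense, and the polynomial is zero.

The number of monomials of weight at most $k$ equals the cardinality of $\Pi_k$. Hence every function on $\Pi_k$ is given by such a polynomial. The weight $k$ part of $A$ therefore has dimension at least $\#\{\lambda\vdash d:|\lambda|\leq k\}$, which is the dimension of $H^{2k}(F^+;\Q)$.
\end{proof}

\begin{proof}[Proof of (1)]
In any given range of degrees, $F^+$ is approximated by a smooth variety $(J\times U)/G^+$, with $U$ open in a representation of $G^+$. By the proof of Lemma~\ref{cohF}, its cohomology in that range is spanned by algebraic classes, hence pure. A smooth variety whose $H^i$ is pure of Hodge weight $i$ for all $i\leq r$ is $r$-formal \cite{Du}. So $\Q[t]\to\Q[t]\otimes\Lambda V$ is a Sullivan model of $F^+\to B\C^*$ through any given degree. This is all we need, because in bounded degrees the cohomology of the spaces of sections depends only on a finite Postnikov stage of $F^+$.

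With rational coefficients we may replace $\PGL_2(\C)$ by $\SU(2)$. Let $\Gamma'$ be the homotopy quotient of $\Gamma_b$ by $\SU(2)$, and let $\mathcal A(\Gamma')$ be its algebra of rational polynomial forms. The universal $\PP$-bundle $\mathcal P\to\Gamma'$ is pulled back from $BS^1\to B\SU(2)$. So $\mathcal P$ is modelled by $\mathcal A(\Gamma')[z]/(z^2-c)$, where $c$ represents a generator of $H^4(B\SU(2))$.

The evaluation map $\mathcal P\to F^+$ pulls $t$ back to the relative canonical class $-2z$. It is therefore modelled by a morphism
$$\Q[t]\otimes\Lambda V\longrightarrow\mathcal A(\Gamma')[z]/(z^2-c),\qquad t\mapsto-2z.$$
The coefficient of $z$ in the image of $\xi$ is the constant $b$. So taking coefficients gives a morphism of differential $\Q[c]$-algebras $M_b\to\mathcal A(\Gamma')$.

Its restriction to the fibre is the morphism $M_b/(c)\to\mathcal A(\Gamma_b)$ adjoint to evaluation. The space $F$ is simply connected, $\Gamma_b$ is connected by the Theorem, and all generators of $M_b$ have positive degree. By Haefliger's theorem on spaces of sections \cite{Ha}, this morphism is a quasi-isomorphism. As $M_b$ is free over $\Q[c]$, comparison with the Serre spectral sequence shows that $M_b\to\mathcal A(\Gamma')$ is a quasi-isomorphism too. The Theorem now gives the isomorphism of rings.

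Finally, in each degree $M_b$ is a finite-dimensional vector space independent of $b$, and the differential is polynomial in $b$. Its rank is therefore constant for large $b$.
\end{proof}

\begin{proof}[Proof of (2)]
Let $\beta_{k,w}$ be the dimension, for large $b$, of the weight $w$ part of $H^k(M_b)$. Since $V_{j,w}=0$ for $j\geq w$, the number $\beta_{k,w}$ vanishes unless $w\leq k\leq2w$. Let $\Phi_+(s)$ and $\Phi_-(s)$ be the sums of the terms $\beta_{k,w}s^w$ over even and odd $k$, respectively. Put $\Phi=\Phi_+-\Phi_-$.

Write $\chi_w=\sum_j(-1)^j\dim V_{j,w}$ and $f(s)=(1-s)h(s)$. Taking Euler characteristics in each weight gives
\begin{equation}\label{euler}
f(s)=\prod_{w\geq2}(1-s^w)^{-\chi_w},\qquad\Phi(s)=\frac{h(s)}{1-s^2}\prod_{w\geq2}(1-s^{w-1})^{-\chi_w}.
\end{equation}

Let $\rho$ be the smallest absolute value of a root of $h$. We claim that $\rho<1$. The polynomial $h$ is monic of degree $d-1$ with constant term $1$. If $\rho\geq1$, all its roots would lie on the unit circle, and $h$ would be palindromic. But the coefficient of $s$ is $1$, while that of $s^{d-2}$ is $\lfloor d/2\rfloor\geq2$.

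Put $\chi(s)=\sum_{w\geq2}\chi_ws^w$. Then $\log f=\sum_{n\geq1}\chi(s^n)/n$, and M\"obius inversion shows that $\chi$ converges for $|s|<\rho$. From \eqref{euler} we get
$$\log\Phi=\Big(1+\frac1s\Big)\log f-\log\big((1-s)(1-s^2)\big)+\sum_{n\geq2}\frac{\chi(s^n)}n\Big(\frac1{s^n}-\frac1s\Big).$$
As $\chi(s)=O(s^2)$, the last two terms are holomorphic on the larger disc $|s|<\sqrt\rho$.

Let $s_0$ be a root of $h$ with $|s_0|=\rho$. If $\Phi$ extended holomorphically to $s_0$, differentiating this identity would show that $\log f$ is meromorphic at $s_0$. This is impossible, because $f'/f$ has a simple pole there. So the radius of convergence of $\Phi$ is exactly $\rho$. On the other hand, $f$ is positive on $[0,1)$, so $\Phi$ does extend holomorphically to the point $s=\rho$.

If one of $\Phi_+$ and $\Phi_-$ had radius of convergence larger than $\rho$, the other would have radius $\rho$ and be regular at $s=\rho$. Its coefficients are non-negative, so this contradicts Pringsheim's theorem. Hence both radii are at most $\rho$. Since $w\leq k\leq2w$, both upper limits in (2) are at least $\rho^{-1/2}>1$.
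\end{proof}

\begin{proof}[Proof of (3)]
For $d=4$ we have $h(s)=1+s+2s^2+s^3$. At $t=1$, the function $\xi$ takes four distinct values. It does not separate the partitions $(3,1)$ and $(2,2)$, whereas $q_2$ does. So $\xi^3$ is not a linear combination of $1,\xi,\xi^2,q_2$, which means that $\xi^3\notin tA$. If $y$ spans the kernel of multiplication by $\xi$ on the weight $2$ part of $A/tA$, we obtain
$$A/tA=\Q[\xi,y]/(\xi y,y^2,\xi^4).$$

The syzygies of these three relations are generated in weights $5$ and $6$. So the generators of $V$ of weight at most $6$ have bidegrees
$$(j,w)=(0,1),\ (0,2),\ (1,3),\ (1,4),\ (1,4),\ (2,5),\ (2,6).$$
Consequently every generator of $M_b$ of weight at most $5$ satisfies $w\geq2j$. The weight $5$ part of $M_b$ thus lies in degrees $8$, $9$ and $10$. Moreover, \eqref{euler} gives
$$\Phi(s)\equiv\frac{h(s)(1-s^3)^2}{(1-s)(1-s^4)(1-s^5)}\equiv1+2s+4s^2+3s^3+2s^4+0\cdot s^5\pmod{s^6}.$$
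Hence $\beta_{9,5}=\beta_{8,5}+\beta_{10,5}$.

Lift $y$ to a generator of $V_{0,2}$, and consider the map $M_b\to\Q[y'']$ that kills all other generators of positive degree. It sends the images of $t$, $\xi$ and $y$ to multiples of $z$ in $\Q[y''][z]/(z^2)$. The relations among $t,\xi,y$ have no linear terms, so this is a chain map. Therefore $(y'')^5$ is non-zero in cohomology, and $\beta_{9,5}\geq\beta_{10,5}\geq1$.
\end{proof}

We end with two comparisons with known results. The coefficients $1,2,4,3,2$ just found are the dimensions of the stable Chow groups of $\Hnf_{4,g}$ in codimensions $0,\dots,4$, computed in \cite[Theorem~1.1]{CL2}.

For $d=3$ we have $A=\Q[t,\xi]/(\xi(\xi+t)(\xi+2t))$. Writing $x=\xi'$, we find that $M_b$ is the Koszul complex on the two elements
$$(b-2)\big(3x^2+b(b-4)c\big),\qquad x^3+(3b^2-12b+8)xc$$
of $\Q[x,c]$. The first eliminates $c$, and the second then becomes $-\frac{8(b-1)(b-3)}{b(b-4)}\,x^3$. So $H^\pu(M_b)=\Q[x]/(x^3)$, in agreement with Zheng's theorem \cite{Zh}.

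\end{document}
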